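\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{proof}[1][Proof]
{\par\noindent{\bf #1.} }{\hspace*{\fill}\nolinebreak{$\Box$}\bigskip\par}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{\bf The Order of Magnitude\\ of Ramsey Numbers $R(3,3,k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that $R(3,3,k)=\Theta(k^3/\log^2k)$. More generally, let $R_s(k)$ be
the least $n$ such that every $(s+1)$-coloring of the edges of $K_n$ has a
triangle in one of the first $s$ colors or a $K_k$ in the last. For every
fixed $s$ we prove
$$R_s(k)\ge (2^{-s}-o(1))\,\frac{k^{s+1}}{\log^s k}.$$
This matches the known upper bound up to a constant factor. For $s\ge2$ it
improves the lower bounds of Alon and R\"odl and of He and Wigderson by a
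factor of order $\log^s k$.

The proof first counts the edges available to a random set of vertices in a
suitable triangle-free graph. The count shows that the set is very unlikely
to be independent, unless nearly all of it lies in one of a few sets
resembling neighborhoods. This remaining configuration is then excluded one
color at a time.
\end{abstract}

\section{Definitions and Preliminaries}

Graphs are finite and simple, logarithms are natural, and
$[n]=\{1,\dots,n\}$. For a graph $G$ we write $e(G)$, $\alpha(G)$ and
$\Delta(G)$ for its number of edges, independence number and maximum degree,
and $N_G(v)$, or $N(v)$, for the neighborhood of a vertex $v$.

An \emph{$(s,k;n)$-coloring} is a coloring of the edges of $K_n$ by
$1,\dots,s+1$ with no monochromatic triangle in colors $1,\dots,s$ and no
$K_k$ in color $s+1$. The least $n$ for which there is no such coloring is
$$R_s(k)=R(\underbrace{3,\dots,3}_{s},k).$$
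Thus $R_0(k)=k$, $R_1(k)=R(3,k)$ and $R_2(k)=R(3,3,k)$. Throughout, $s$ is
fixed and $k$ tends to infinity.

Let $G_v$ be the graph left when $v$ and its neighbors are removed from $G$.
If $Z(v)=\sum_{u\in N(v)}\deg(u)$, and $T(v)$ is the number of triangles
containing $v$, then
$$e(G_v)=e(G)-Z(v)+T(v).\eqno{(1)}$$

We use the Chernoff bound in the following form. If $X$ is binomial with
mean at most $\mu$, and $z\ge\mu>0$, then
$$\PP(X\ge z)\le(\mu/z)^ze^{z-\mu}\le(e\mu/z)^z.\eqno{(2)}$$

\section{Summary of Prior and New Results}

The order of magnitude of $R(3,k)$ is given by the upper bound of Ajtai,
Koml\'os and Szemer\'edi \cite{AKS} and the lower bound of Kim \cite{Kim}.
The best constants are due to Shearer \cite{She} and to Hefty, Horn, King and
Pfender \cite{HHKP}. A short proof of Kim's theorem appeared recently in
\cite{HHHKP}.

\begin{thm}[\cite{HHKP,She}]
$(\frac12-o(1))\,k^2/\log k\le R(3,k)\le(1+o(1))\,k^2/\log k$.
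\end{thm}

Less has been known for more colors. Erd\H{o}s and S\'os conjectured that
$R(3,3,k)/R(3,k)$ tends to infinity. Alon and R\"odl \cite{AR} confirmed this
by determining $R_s(k)$ up to a power of $\log k$. The next theorem gives
their bounds as refined by Sudakov (for the upper bound, see \cite{AR}) and
by He and Wigderson \cite{HW}. To our knowledge these are the best previous
bounds for $s\ge2$.

\begin{thm}[\cite{AR,HW}]
For fixed $s\ge 1$,
$$\Omega\big(k^{s+1}/\log^{2s}k\big)\le R_s(k)\le O\big(k^{s+1}/\log^sk\big).$$
\end{thm}

We close the gap by showing that the upper bound has the right order.

\begin{thm}\label{thm:main}
For every fixed $s\ge1$,
$$(2^{-s}-o(1))\frac{k^{s+1}}{\log^sk}\le R_s(k)\le
(s!+o(1))\frac{k^{s+1}}{\log^sk}.$$
In particular, $R(3,3,k)/R(3,k)=\Theta(k/\log k)$.
\end{thm}

The new part is the lower bound for $s\ge2$, shown in bold in Table~1. For
$s=1$ we recover Theorem~1.

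\begin{table}[h]
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
number&previous lower bound&lower bound&upper bound\\
\hline
$R(3,k)$&$\frac12k^2/\log k$&$\frac12k^2/\log k$&$k^2/\log k$\\
$R(3,3,k)$&$\Omega(k^3/\log^4k)$&{\boldmath$\frac14k^3/\log^2k$}&$2k^3/\log^2k$\\
$R(3,3,3,k)$&$\Omega(k^4/\log^6k)$&{\boldmath$\frac18k^4/\log^3k$}&$6k^4/\log^3k$\\
\hline
\end{tabular}
\caption{Bounds on $R_s(k)$ for $s\le3$, omitting factors $1+o(1)$.}
\end{center}
\end{table}

Our plan resembles the proof of $R(3,10)\le42$ by Goedgebeur and
Radziszowski \cite{GR}. They use (1) to define a nonnegative
\emph{deficiency}, a notion going back to Graver and Yackel \cite{GY}. This
edge count leaves a single possible structure, a 9-regular graph, which they
exclude by a separate argument. We use (1) itself for the upper bound. For
the lower bound we apply two analogous steps to a hypothetical independent
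set. An edge count assigns it a deficiency, a small deficiency forces one
particular structure, and that structure is excluded separately.

The probabilistic tools come from two other papers. The triangle-free graph
of Section~4 is a version of the overlay of two blow-ups introduced in
\cite{HHKP}. The idea of weighing the sizes of the two projections of a set
against the pairs still open to edges is also taken from there. Pulling a
triangle-free graph back along independent random maps, one for each color,
is the method of \cite{AR}. That method usually requires a bound on the
number of \emph{all} independent sets, and this is where the logarithms are
lost. We bound only those independent sets that are not concentrated on one
of polynomially many exceptional sets (Theorem~\ref{thm:seq}). The others are
handled by passing to subsets.

Section~3 proves the upper bound. Section~4 describes the triangle-free
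graph, Section~5 studies its independent sets, and Section~6 proves the lower
bound.

\section{Edge Counting and the Upper Bound}

The argument of this section is essentially that of Shearer \cite{She}. We
include it to obtain the constant $s!$. Let
$f(x)=(x\log x-x+1)/(x-1)^2$, extended continuously to $[0,\infty)$. As noted
in \cite{She}, $f$ is decreasing and convex, $f(0)=1$,
$f(x)\sim(\log x)/x$, and for $x>0$
$$(x+1)f(x)+x(x-1)f'(x)=1.\eqno{(3)}$$

\begin{lem}\label{lem:shearer}
Let $\tau\ge0$ and $h=1+3\tau$. Let $G$ have $n$ vertices and average degree
$d$, and suppose that every induced subgraph $G'$ has at most $\tau e(G')$
triangles. Then $\alpha(G)\ge(n/h)f(d/h)$.
\end{lem}

\begin{proof}
Put $g(x)=f(x/h)/h$ and use induction on $n$. The case $d=0$ is trivial. Let
$n_v$ be the order of $G_v$. Induction and convexity give, also when $n_v=0$,
$$\alpha(G)\ge1+\alpha(G_v)\ge1+n_vg(d)+g'(d)\big(2e(G_v)-dn_v\big).$$
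Now average over $v$. The mean of $n_v$ is $n-1-d$. The mean of $Z(v)$ is the
mean of $\deg(v)^2$, which is at least $d^2$, and the mean of $T(v)$ is at
most $3\tau d/2$. By (1), the mean of $2e(G_v)-dn_v$ is at most $-d(d-h)$.
Since $g'\le0$, with $x=d/h$ we obtain
$$\alpha(G)-ng(d)\ge1-(d+1)g(d)-d(d-h)g'(d)\ge1-(x+1)f(x)-x(x-1)f'(x),$$
and the last expression is $0$ by (3).
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Assume inductively that $R_j(k)\le D_j$ for $0\le j<s$, where
$D_j=(j!+o(1))k^{j+1}/\log^jk$. Take an $(s,k;n)$-coloring, and let $G$ be
the union of colors $1,\dots,s$. Then $\alpha(G)<k$.

For $i\le s$, the set of vertices joined to $v$ in color $i$ spans no edge of
color $i$. Hence $\Delta(G)\le sD_{s-1}$. Similarly, for distinct $i,j\le s$,
at most $D_{s-2}$ vertices are joined to $u$ in color $i$ and to $v$ in color
$j$. Every triangle of $G$ has a vertex at which its two edges differ in
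color. Charging the triangle to the opposite edge shows that
Lemma~\ref{lem:shearer} applies with $\tau=s(s-1)D_{s-2}$, or with $\tau=0$
if $s=1$. In both cases $sD_{s-1}/h=k^{1+o(1)}$, so
$$k>\frac nh\,f\Big(\frac{sD_{s-1}}h\Big)=(1+o(1))\frac{n\log k}{sD_{s-1}}.$$
Therefore $n\le(s!+o(1))k^{s+1}/\log^sk$.
\end{proof}

\section{The Triangle-Free Graph}

Fix $0<\eps<1/2$ and define the constants
$$\delta=\frac{\eps^3}{256},\qquad \xi=\frac{\delta^2}{2}e^{-1-2/\delta^2},
\qquad \ell=1+\Big\lceil\frac{18}{\delta\xi}\Big\rceil,\qquad
\kappa=\frac{\delta\xi}{12\ell^3}.$$
Let $p$ be sufficiently small in terms of $\eps$. Put $L=\log(1/p)$ and
$M=\lceil p^{-2+\delta}\rceil$, and let $t$ be an integer with
$$(1+\eps)L/p\le t\le L^2/p.\eqno{(4)}$$
In Sections 4 and 5 all asymptotic notation refers to $p\to0$, and is uniform
in $t$ and in the graphs and sequences considered. Note that $pM=o(t)$.

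\subsection*{Base Graphs}

A graph $F$ on $[M]$ is \emph{good} if $\Delta(F)\le(1+\eps)pM$ and every
subgraph with $v\le\ell^2$ vertices has at most $(2-\delta)v$ edges. The
random graph $G(M,p)$ is good with probability $1-o(1)$. Indeed, the degree
condition follows from (2). For fixed $v$ and $m>(2-\delta)v$, the expected
number of subgraphs with $v$ vertices and $m$ edges is $O(M^vp^m)=o(1)$.

Let $F$ be good and let $X\subseteq[M]$ with $1\le|X|\le\ell$. Then
$$\text{fewer than $2|X|/\delta$ vertices outside $X$ have two or more
neighbors in $X$.}\eqno{(5)}$$
Otherwise $m=\lceil2|X|/\delta\rceil$ of them would form with $X$ a subgraph
on $|X|+m\le\ell^2$ vertices with at least $2m>(2-\delta)(|X|+m)$ edges. In
particular, two distinct vertices have fewer than $4/\delta$ common
neighbors.

Vertices $x,y$ are \emph{closed} in $F$ if $x=y$ or they have a common
neighbor. Consider a sequence $(y_i)_{i\in I}$ of vertices of $F$, where
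$I\subseteq[t]$. A vertex $w$ is \emph{heavy} if $y_i\in N(w)$ for at least
$\kappa t$ indices $i\in I$, and \emph{light} otherwise. For heavy $w$, the
\emph{part} $Y_w$ consists of the indices $i\in I$ such that $w$ is the least
heavy neighbor of $y_i$. The parts are disjoint, but they need not cover $I$.
A pair of distinct indices $i,j\in I$ is \emph{stray} if $y_i,y_j$ are closed
and no part contains both $i$ and $j$.

\begin{lem}\label{lem:stray}
If $F$ is good and no value occurs more than $t^{1-\delta}$ times in
$(y_i)_{i\in I}$, then there are at most $2/\kappa$ heavy vertices and at
most $\xi t^2$ stray pairs.
\end{lem}

\begin{proof}
By (5), any two neighborhoods share at most $(4/\delta)t^{1-\delta}=o(t)$
terms of the sequence. So the neighborhoods of $\lfloor2/\kappa\rfloor+1$
heavy vertices would together contain at least $2t-o(t)$ terms, which is
impossible. This proves the first assertion. It also shows that only $o(t)$
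terms have two heavy neighbors.

Call an ordered pair $(i,j)\in I^2$ \emph{linked} if $y_i\ne y_j$ and these
two vertices have a light common neighbor. A stray pair that is not linked
either has $y_i=y_j$ or involves a term with two heavy neighbors. There are
$o(t^2)$ such pairs. It therefore suffices to show that the number
$\theta t^2$ of linked ordered pairs satisfies $\theta\le\xi$.

Sample $\ell$ indices from $[t]$ uniformly and independently, and discard
those outside $I$. The sample is \emph{degenerate} if two of its members have
the same value $y_i$, or if three have distinct values with a light common
neighbor. Two distinct values have fewer than $4/\delta$ common neighbors,
and a further sampled term is adjacent to a given light vertex with
probability less than $\kappa$. Hence the sample is degenerate with
probability at most
$$\ell^2t^{-\delta}+4\ell^3\kappa/\delta=\xi/3+o(1).$$
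In a nondegenerate sample, choose a light common neighbor for each unordered
linked pair. The chosen vertices are distinct. At most $\ell$ of them are
sampled values, and by (5) at most $2\ell/\delta$ are not. So the sample has
at most $3\ell/\delta$ unordered linked pairs. Taking expectations,
$$\theta\binom\ell2\le\frac{3\ell}\delta+\Big(\frac\xi3+o(1)\Big)\binom\ell2,$$
and thus $\theta\le2\xi/3+o(1)$.
\end{proof}

\subsection*{Gluing Two Base Graphs}

For a graph $F$ on $[M]$, form $F'$ by deleting every edge whose ends have a
common neighbor in $F$ smaller than both of them. Then $F'$ is triangle-free.

Let $F_1,F_2$ be graphs on $[M]$. For $r\in\{1,2\}$ write $\bar r=3-r$.
Following \cite{HHKP}, define a graph $H=H(F_1,F_2)$ on $[M]^2$ as follows.
Vertices $(x_1,x_2)$ and $(y_1,y_2)$ form an \emph{edge of type $r$} if
$$x_ry_r\text{ is an edge of }F_r',\quad\text{and}\quad
x_{\bar r},y_{\bar r}\text{ are not closed in }F_{\bar r}.$$
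They are adjacent in $H$ if they form an edge of at least one type.

\begin{lem}\label{lem:trifree}
The graph $H$ is triangle-free.
\end{lem}

\begin{proof}
Two edges of any triangle, say $xy$ and $xz$, have a common type $r$. Then
$y_r,z_r$ are closed in $F_r$, so $yz$ is not of type $\bar r$. Hence $yz$ is
of type $r$, and $x_ry_rz_r$ is a triangle in $F_r'$, a contradiction.
\end{proof}

A \emph{cross} of $H$ is a set of the form
$$\big(N_{F_1}(w_1)\times[M]\big)\cup\big([M]\times N_{F_2}(w_2)\big),
\qquad w_1,w_2\in[M].$$
Every neighborhood in $H$ lies in a cross, and there are at most $M^2$
crosses. If $F_1$ and $F_2$ are good, then each cross has at most $\rho M^2$
vertices, where
$$\rho=2(1+\eps)p.$$

\section{Independent Sequences}

Let $U=(u_1,\dots,u_t)$ be a sequence in $[M]^2$, with
$u_i=(u_{i,1},u_{i,2})$. We call $U$ \emph{independent} if no two terms are
adjacent in $H$, and \emph{spread} if every cross contains fewer than
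$(1-\eps)t$ terms. A uniformly random sequence lies inside a given
neighborhood with probability roughly $(2p)^t$. The next theorem says that
the spread independent sequences are much rarer than that.

\begin{thm}\label{thm:seq}
Suppose that $t$ satisfies $(4)$. Let $F_1,F_2$ be copies of $G(M,p)$ and let
$u_1,\dots,u_t$ be uniform in $[M]^2$, all chosen independently. Then
$$\PP\big(F_1,F_2\text{ are good, and $U$ is spread and independent}\big)
\le p^{(1+\delta)t}.$$
\end{thm}

A sequence can avoid edges either by repeating coordinates or by chance. We
first estimate the cost of repetitions, and then show that the two costs
cannot both be small.

\subsection*{Patterns}

For $r\in\{1,2\}$, call a value \emph{frequent} in coordinate $r$ if it
occurs more than $t^{1-\delta}$ times among $u_{1,r},\dots,u_{t,r}$. Let
$C_r$ be the set of indices $i$ for which $u_{i,r}$ is frequent. Let $A_r$ be
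the set of indices $i\notin C_r$ at which the value $u_{i,r}$ occurs for the
first time. The \emph{pattern} of $U$ is $(A_1,C_1,A_2,C_2)$, and there are
at most $9^t$ patterns. Put
$$a_r=|A_r|/t,\qquad c_r=|C_r|/t,\qquad \sigma=a_1+a_2-1,\qquad c=c_1+c_2.$$
Since $a_r+c_r\le1$, we have $\sigma+c\le1$.

\begin{lem}\label{lem:pattern}
A uniformly random $U$ has a given pattern with probability at most
$p^{(1-\sigma+c-8\delta)t}$.
\end{lem}

\begin{proof}
Consider coordinate $r$. There are at most $t^\delta$ frequent values, so the
set of them can be chosen in at most $(M+1)^{t^\delta}\le p^{-\delta t}$
ways. Fix this set and reveal the terms in order. A term indexed by $C_r$
must fall in the set, which has probability at most
$t^\delta/M\le p^{2-3\delta}$. A term indexed outside $A_r\cup C_r$ must
repeat an earlier value, which has conditional probability at most
$t/M\le p^{1-2\delta}$. Altogether the probability is at most
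$p^{(1-a_r+c_r-4\delta)t}$. The two coordinates are independent, and the
lemma follows.
\end{proof}

\subsection*{Deficiency}

Now fix $U$ and good graphs $F_1,F_2$. Lemma~\ref{lem:stray} applies to the
sequence $(u_{i,r})_{i\notin C_r}$ in $F_r$. Let $W_r$ be its set of heavy
vertices, and let $Y_{r,w}$, for $w\in W_r$, be its parts. The values
$u_{i,r}$ with $i\in A_r$ are distinct, so each part meets $A_r$ in at most
$\Delta(F_r)=o(t)$ indices. As $|W_r|\le2/\kappa$, this gives
$$\Big|A_r\cap\bigcup_wY_{r,w}\Big|=o(t).\eqno{(6)}$$

We look for edges of type $r$ among the indices in
$B_r=A_r\setminus C_{\bar r}$. Put
$$b_r=\frac{|B_r|}t,\qquad \beta_{r,w}=\frac{|B_r\cap Y_{\bar r,w}|}t,\qquad
Q_r=\frac12\Big(b_r^2-\sum_{w\in W_{\bar r}}\beta_{r,w}^2\Big),\qquad
Q=Q_1+Q_2.$$
Up to an error $O(t)$, the number of pairs in $B_r$ that do not lie in a
common part $Y_{\bar r,w}$ is $Q_rt^2$. Also $Q_r\ge0$, and
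$b_r\ge a_r-c_{\bar r}$ gives
$$b_1+b_2\ge1+\sigma-c.\eqno{(7)}$$
The \emph{deficiency} of $U$ is
$$\gamma(U)=c-\sigma+(1+\eps)Q.$$
Roughly speaking, the probability that the pattern occurs and that the
available pairs all miss the edges is at most $p^{(1+\gamma(U))t}$.

\begin{lem}\label{lem:def}
If $F_1,F_2$ are good and $U$ is spread, then $\gamma(U)\ge16\delta$.
\end{lem}

\begin{proof}
Suppose that $\gamma(U)<16\delta=\eps^3/16$. We first show that
$$\sigma\ge-\eps/16,\qquad c\le\eps/4+o(1),\qquad Q\le\eps^2/16+o(1).
\eqno{(8)}$$

\noindent{\bf Case 1: $\sigma\le0$.}
Here $\gamma(U)$ is the sum of the nonnegative terms $c$, $-\sigma$ and
$(1+\eps)Q$, and (8) is immediate.

\medskip
\noindent{\bf Case 2: $\sigma>0$.}
Let $g_r=b_r-\sum_w\beta_{r,w}$, so that $0\le g_r\le b_r$. The parts
$Y_{\bar r,w}$ avoid $C_{\bar r}$. By (6) their union therefore has at most
$(1-c_{\bar r}-a_{\bar r}+o(1))t$ elements. Hence
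$$g_r\ge(a_r-c_{\bar r})-(1-c_{\bar r}-a_{\bar r})-o(1)=\sigma-o(1).$$
Put $g=\min\{g_1,g_2,\sigma\}$, so that $g\ge 0$ and $g=\sigma-o(1)$. Then
$$Q_r\ge\tfrac12\big(b_r^2-(b_r-g_r)^2\big)
\ge\tfrac12\big(b_r^2-(b_r-g)^2\big)=gb_r-\tfrac12g^2.$$
Adding these two inequalities and using (7),
$$Q\ge g(1+\sigma-c)-g^2\ge g(1-c)=\sigma(1-c)-o(1).$$
Since $1-\sigma\ge c$, it follows that
$$\gamma(U)\ge c(1-\sigma)+\eps Q-o(1)\ge c^2+\eps Q-o(1),$$
which implies (8).

\medskip
Choose $w_{\bar r}\in W_{\bar r}$ maximizing $\beta_{r,w}$, and call the
maximum $\beta_r$. If $W_{\bar r}$ is empty, take any vertex $w_{\bar r}$,
regard its part as empty, and put $\beta_r=0$. We have
$$2Q_r\ge b_r(b_r-\beta_r)\ge(b_r-\beta_r)^2,$$
so $\beta_1+\beta_2\ge b_1+b_2-2\sqrt Q$. Every term indexed by
$B_1\cap Y_{2,w_2}$ or by $B_2\cap Y_{1,w_1}$ lies in the cross determined by
$w_1,w_2$. By (6), these two index sets have only $o(t)$ common elements. By
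(7) and (8), the fraction of the terms lying in this cross is at least
$$1+\sigma-c-2\sqrt Q-o(1)\ge1-\frac\eps{16}-\frac\eps4-\frac\eps2-o(1)>1-\eps.$$
Thus $U$ is not spread.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seq}]
Fix $U$, and let $\mathcal E$ be the event that $F_1,F_2$ are good and $U$ is
spread and independent. Put $q=(16\delta+\sigma-c)/(1+\eps)$, which depends
only on the pattern of $U$.

Let $P_r$ be the set of pairs $\{u_{i,r},u_{j,r}\}$ such that $i,j$ are
distinct indices in $B_r$, no part $Y_{\bar r,w}$ contains both, and neither
$u_{i,r}$ nor $u_{j,r}$ is in $W_r$. Different pairs of indices give
different pairs of vertices, because $B_r\subseteq A_r$. On $\mathcal E$ we
have $|P_r|\ge Q_rt^2-O(t)$, and Lemma~\ref{lem:def} gives $Q\ge q$. Hence
$$|P_1|+|P_2|\ge(q-\delta)t^2.\eqno{(9)}$$
Let $X_r$ be the number of edges of $F_r$ in $P_r$. We split $\mathcal E$
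into two cases.

\medskip
\noindent{\bf Case 1: $X_1+X_2\le2\delta^2pt^2$.}
There are at most $(M+1)^{4/\kappa}$ possibilities for $(W_1,W_2)$. Fix one,
and define the parts, the sets $P_r$ and the numbers $X_r$ from these fixed
sets. For each $r$, reveal the pairs of $F_r$ that meet $W_r$. This
determines the parts, and so determines $P_1$ and $P_2$, while no pair of
$P_r$ has been revealed in $F_r$. Thus $X=X_1+X_2$ is conditionally binomial,
with $m=|P_1|+|P_2|\le t^2$ trials and success probability $p$.

If (9) holds, then Markov's inequality applied to $\delta^X$ gives
$$\PP(X\le2\delta^2pt^2)\le
\exp\big(2\delta^2\log(1/\delta)\,pt^2-(1-\delta)pm\big)
\le\exp\big(-(q-3\delta)pt^2\big).$$
If $q\ge3\delta$, then by (4) this is at most
$p^{(1+\eps)(q-3\delta)t}\le p^{(10\delta+\sigma-c)t}$. If $q<3\delta$, then
$p^{(10\delta+\sigma-c)t}>1$ and is trivially an upper bound. So Case~1 has
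probability at most
$$(M+1)^{4/\kappa}\,p^{(10\delta+\sigma-c)t}.$$

\medskip
\noindent{\bf Case 2: $X_r>\delta^2pt^2$ for some $r$.}
Fix $r$ and condition on a good graph $F_{\bar r}$. For distinct
$i,j\in B_r$, call the pair $\{u_{i,r},u_{j,r}\}$ \emph{blocked} if at least
one of the following holds:
\begin{itemize}
\item[(a)] $\{i,j\}$ is stray for the sequence
$(u_{h,\bar r})_{h\notin C_{\bar r}}$ in $F_{\bar r}$;
\item[(b)] $u_{i,r}$ and $u_{j,r}$ have a common neighbor in $F_r$ smaller
than both.
\end{itemize}
If an edge of $F_r$ lies in $P_r$ and is not blocked, then it belongs to
$F_r'$ and the other two coordinates are not closed. It then gives an edge
$u_iu_j$ of type $r$. So on $\mathcal E$ every edge counted by $X_r$ is
blocked.

By Lemma~\ref{lem:stray}, at most $\xi t^2$ pairs satisfy (a). If $F_r$ is
good, then the sequence $(u_{i,r})_{i\in B_r}$ has no heavy vertices, since
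its terms are distinct and $\Delta(F_r)<\kappa t$. All its closed pairs are
therefore stray, and by the same lemma at most $\xi t^2$ pairs satisfy (b).
Consequently, in Case~2 there are at most $2\xi t^2$ blocked pairs, and more
than $\delta^2pt^2$ of them are edges of $F_r$.

Reveal the pairs of $F_r$ in increasing order of their smaller element.
Whether a pair is blocked is known before that pair is revealed. So the
number of edges among the first $\lfloor2\xi t^2\rfloor$ blocked pairs is
stochastically dominated by a binomial variable with mean at most
$2\xi pt^2$. By (2), the choice of $\xi$, and (4), the probability in
question is at most
$$(2e\xi/\delta^2)^{\delta^2pt^2}=e^{-2pt^2}\le p^{2t}.$$
Summing over $r$, Case~2 has probability at most $2p^{2t}$.

\medskip
Finally, average over $U$. By Lemma~\ref{lem:pattern}, the probability in the
theorem is at most
$$9^t(M+1)^{4/\kappa}\,p^{(1+2\delta)t}+2p^{2t},$$
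and this is at most $p^{(1+\delta)t}$ when $p$ is small.
\end{proof}

\section{The Lower Bound on $R_s(k)$}

It remains to deal with the sets that are not spread. Such a set can be
shrunk into a cross at little loss of size. We repeat this for as many colors
as possible.

\medskip
\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Fix $s\ge1$ and $0<\eps<1/2$, and let $k$ be large. Put
$$t_0=(1-\eps)^sk,\qquad p=\frac{(1+\eps)\log k}{t_0},\qquad
n=\big\lfloor(1-\eps)\,t_0\,\rho^{-s}\big\rfloor,$$
where $\rho=2(1+\eps)p$ as before. Then $L\le\log k$ and $L\sim\log k$, so
every integer $t$ with $t_0\le t\le k$ satisfies (4).

For each $i\in[s]$ choose two base graphs from $G(M,p)$ and a uniformly
random map $\varphi_i\colon[n]\to[M]^2$, making all choices independently.
Let $H_i$ be the graph obtained by gluing the two base graphs. Give a pair
$uv$ in $[n]$ the least color $i\in[s]$ for which $\varphi_i(u)\varphi_i(v)$
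is an edge of $H_i$, and color $s+1$ if there is no such $i$. By
Lemma~\ref{lem:trifree}, none of the colors $1,\dots,s$ contains a triangle.
With probability $1-o(1)$ all $2s$ base graphs are good.

Suppose that they are good and that $S$ is a $k$-clique in color $s+1$. Start
with $T=S$ and $J=\emptyset$, and repeat the following step as long as
possible. If, for some $i\in[s]\setminus J$, the map $\varphi_i$ sends at
least $(1-\eps)|T|$ vertices of $T$ into one cross of $H_i$, then replace $T$
by the set of these vertices and add $i$ to $J$. There are at most $s$ steps.
The final set $T$ has size $t$ with $t_0\le t\le k$, and
\begin{itemize}
\item for $i\in J$, the set $\varphi_i(T)$ lies in a cross of $H_i$;
\item for $i\notin J$, the sequence $(\varphi_i(v))_{v\in T}$ is spread and
independent in $H_i$.
\end{itemize}
We show that the probability that the base graphs are good and such a pair
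$(T,J)$ exists is $o(1)$.

\medskip
\noindent{\bf Case 1: $J=[s]$.}
Condition on good base graphs, and choose one cross in each $H_i$. There are
at most $M^{2s}$ choices. The number of vertices that are mapped into all $s$
chosen crosses is binomial with mean at most $n\rho^s\le(1-\eps)t_0$. By (2),
it reaches $t_0$ with probability at most
$((1-\eps)e^\eps)^{t_0}\le e^{-\eps^2t_0/2}$. Since $M\le k^2$, the union
bound gives $o(1)$.

\medskip
\noindent{\bf Case 2: $J\ne[s]$.}
Fix $J$ and a set $T$ of size $t$. For each color $i$, consider the event
that its two base graphs are good and its condition above holds. These $s$
events are independent. For $i\in J$ the probability is at most $M^2\rho^t$.
For $i\notin J$ it is at most $p^{(1+\delta)t}\le(\rho p^\delta)^t$, by
Theorem~\ref{thm:seq}. Some color lies outside $J$, so the product is at most
$M^{2s}(\rho^sp^\delta)^t$. Since $\binom nt\le(en/t)^t\le(e\rho^{-s})^t$,
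the sum over all $T$ and $J$ is at most
$$2^sM^{2s}\sum_{t\ge t_0}(ep^\delta)^t=o(1).$$

\medskip
Hence an $(s,k;n)$-coloring exists for all large $k$, and
$$R_s(k)\ge n+1>\frac{(1-\eps)^{s^2+s+1}}{(1+\eps)^{2s}}\cdot
\frac{k^{s+1}}{2^s\log^sk}.$$
As $\eps$ is arbitrary, the lower bound follows.
\end{proof}

Theorem~\ref{thm:main} settles the order of magnitude of $R_s(k)$ for every
fixed $s$. It does not give an asymptotic formula: the two constants differ
by the factor $2^ss!$. For $s=1$ this is the factor $2$ that remains open for
$R(3,k)$, and for $R(3,3,k)$ it is $8$.

\end{document}
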